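\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sm}{\setminus}

\title[Invariant minimal matchings of two Poisson processes]{Uniqueness and Classification of Invariant Minimal Matchings of Two Poisson Processes on $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

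\begin{abstract}
We classify the translation invariant matchings between two independent Poisson processes on $\R^d$ which cannot be improved, for the cost $|x-y|^\gamma$, by rearranging finitely many edges. For $0<\gamma<1$ and $d\ge2$ there is exactly one. For $\gamma\ge1$ and $d\ge3$ there is exactly one ergodic such matching for each value of the mean displacement. These matchings are deterministic functions of the points, and no moment hypothesis is needed. As an application, the optimal bipartite matching on a large torus converges locally and is stable under perturbation.
\end{abstract}

\maketitle

\section{Introduction}

Matching two random clouds of points at the least total cost is a basic optimization problem of geometric probability. The value of the optimum has been studied intensely since the work of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. Much less is known about the optimizer, and in particular about whether it has a canonical infinite volume version. In the language of disordered systems, this is the problem of counting ground states. In this article we solve it for the translation invariant ground states of the \textbf{two-colour Poisson matching}.

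Let $\cR$ (red) and $\cB$ (blue) be independent Poisson processes of intensity one on $\R^d$, and let $\omega=(\cR,\cB)$. A \textbf{matching} $M$ is a bijection between $\cR$ and $\cB$. We write $Mz$ for the partner of a point $z$ of either colour, and also regard $M$ as a set of edges. For $\gamma>0$, the matching is \textbf{$\gamma$-minimal} if
\[
\sum_{x\in A}|Mx-x|^\gamma\le\sum_{x\in A}|M\sigma(x)-x|^\gamma
\]
for every finite $A\subset\cR$ and every permutation $\sigma$ of $A$. A random matching is \textbf{invariant} (or \textbf{ergodic}) if the law of $(\omega,M)$ is invariant (or invariant and ergodic) under translations. It is a \textbf{factor} if it is invariant and a measurable function of $\omega$. For invariant $M$ we write
\[
\av{g}_M:=\E\sum_{x\in\cR\cap[0,1)^d}g(x,Mx).
\]
We say that $M$ has \textbf{finite cost} if $\av{|y-x|^\gamma}_M<\infty$, and call $\av{y-x}_M$ its \textbf{mean displacement}.

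Holroyd, Janson and W\"astlund \cite{HJW} asked when $\gamma$-minimal matchings exist, when they are unique, and when extra randomness is needed to construct them. For two colours they gave a complete classification in $d=1$. In higher dimensions they showed by a limiting argument that invariant $\gamma$-minimal matchings exist when
\begin{equation}\label{eq:range}
d\ge2\text{ and }0<\gamma<1,\qquad\text{or}\qquad d\ge3\text{ and }1\le\gamma<\infty .
\end{equation}
We assume \eqref{eq:range} throughout. Our main theorem identifies all these matchings.

\begin{thm}\label{thm:main}\leavevmode
\begin{enumerate}[(i)]
\item Let $d\ge2$ and $0<\gamma<1$. There is a $\gamma$-minimal factor matching $M_0$ of finite cost, and every invariant $\gamma$-minimal matching equals $M_0$ almost surely.
\item Let $d\ge3$ and $\gamma\ge1$. For each $v\in\R^d$ there is a $\gamma$-minimal factor matching $M_v$ of finite cost and mean displacement $v$. Every ergodic $\gamma$-minimal matching equals one of the $M_v$ almost surely, and every invariant $\gamma$-minimal matching is a mixture of them.
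\end{enumerate}
\end{thm}

The parameter $v$ is easiest to see when $\gamma=2$. Translating all red points by $v$ then changes no comparison between finite rearrangements, and $M_v$ is obtained by applying $M_0$ to $(\cR+v,\cB)$. There is no such symmetry for other exponents.

We construct the matchings by tilting the cost. Put
\[
c_\zeta(x,y):=|y-x|^\gamma-\zeta\cdot(y-x).
\]
The \textbf{admissible} tilts are $\zeta=0$ if $\gamma<1$, all $|\zeta|<1$ if $\gamma=1$, and all $\zeta\in\R^d$ if $\gamma>1$. Let $\T_n=(\R/n^{1/d}\Z)^d$, and let $\omega_n$ consist of red points $X_1,\dots,X_n$ and blue points $Y_1,\dots,Y_n$, independent and uniform on $\T_n$. On the torus, $c_\zeta(x,y)$ denotes the smallest value over all lifts of $x$ and $y$. Let $M^{(n)}$ be the matching of $\omega_n$ with the least total $c_\zeta$-cost. We couple $\omega_n$ with $\omega$ so that, with probability tending to one, they agree on a ball around the origin whose radius tends to infinity.

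\begin{thm}\label{thm:unique}
Let $\zeta$ be admissible. There is a $\gamma$-minimal factor matching $M^\zeta$ which minimizes $\av{c_\zeta}_M$ over all invariant matchings, and every minimizer equals $M^\zeta$ almost surely. Furthermore, with probability tending to one, all the points in any fixed ball have the same partners in $M^{(n)}$ as in $M^\zeta$.
\end{thm}

Our last result says that the optimum on the torus is stable. The first part is what Aldous \cite{Ald} calls asymptotic essential uniqueness, and the second is the absence of disorder chaos.

\begin{thm}\label{thm:stable}
Let $\zeta=0$.
\begin{enumerate}[(i)]
\item If $\widehat M^{(n)}$ is a random matching of $\omega_n$ whose cost exceeds the optimum by $o(n)$ in probability, then $\E|M^{(n)}\Delta\widehat M^{(n)}|=o(n)$.
\item Resample each point of $\omega_n$ independently with probability $\eps$, and let $M^{(n,\eps)}$ be the new optimal matching. Then $\lim_{\eps\to0}\limsup_{n}n^{-1}\E|M^{(n)}\Delta M^{(n,\eps)}|=0$.
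\end{enumerate}
\end{thm}

\begin{rem}
For $d=2$ and $\gamma>1$ there is no invariant $\gamma$-minimal matching, by Huesmann, Mattesini and Otto \cite{HMO1,HMO2}. We do not treat the case $(d,\gamma)=(2,1)$, and we make no claim about minimal matchings that are not invariant. Unmatched points are allowed in \cite{HJW}, but as noted there, invariant minimal matchings have none.
\end{rem}

Invariant Poisson matchings were studied systematically in \cite{HPPS}, and unbalanced minimal matchings recently in \cite{AG}. The closest uniqueness theorem in higher dimensions is that of Huesmann and Sturm \cite{HS}, who showed that the optimal invariant transport from Lebesgue measure to a Poisson process is unique. That result relies on one marginal being absolutely continuous, which forces an average of two optimizers to be a map. No such principle is available between two point processes. For the finite problem, convergence of the rescaled cost is proved in \cite{BB,GT}, and Huesmann and Wachtel \cite{HW} identify the limit with the least mean cost in infinite volume for $\gamma\ge1$. Moments of the edge lengths are studied in \cite{GKT}, and fluctuations of the quadratic cost in \cite{FM,Feng}. To our knowledge, the classification in Theorem \ref{thm:main} was not known for any pair $(d,\gamma)$ in \eqref{eq:range}.

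Our proof takes its plan from the work of Krishnan and Ray \cite{KR} on the disordered monomer-dimer model, which in turn builds on Newman and Stein \cite{NS} and on the metastates of Aizenman and Wehr \cite{AW}. They superimpose two ground states and use the argument of Burton and Keane \cite{BK} to reduce the difference to bi-infinite paths. They then attach to each path a number which, by translation invariance, no single site can control, and contradict this by modifying the disorder near one site. Their number is defined through monomers, and their modification uses independent edge weights. We have neither, and the main new step is to find a substitute.

\subsection{Outline of the proof}
Delete a red point $x$, and let $\psi_x(y)$ be the optimal cost when the blue point $y$ is deleted as well. This \textbf{cavity potential}, familiar from the mean field assignment problem \cite{Ald}, does not depend on the position of $x$. We show that the cavity potentials of two different points differ by a function whose oscillation over the whole torus is bounded in expectation. We need no such bound on the potentials themselves.

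Next we take a subsequential limit of the optimal matching together with its cavity potentials. By duality the limit $M$ is a minimizer. We superimpose it with any other minimizer. The edges which are not decided by $\omega$ form disjoint bi-infinite paths.

To each such path we attach the price of switching $M$ along the entire path. It is finite because of the oscillation bound. Its conditional expectation given $\omega$ can be computed at any red point $x$ of the path, and the answer is always the same. It can therefore be read off from far away along the path, without looking at $x$. This step is in the spirit of Lyons and Schramm \cite{LS}. On the other hand, the formula at $x$ depends explicitly on the position of $x$. This confines $x$ to a Lebesgue null set determined by the other points, which is impossible for a Poisson process.

Finally, we show that an arbitrary ergodic $\gamma$-minimal matching has finite cost and has a potential with a well defined slope. The slope tells us which tilted cost it minimizes, so Theorem \ref{thm:unique} identifies it.

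\subsection{Outline of the paper}
Section \ref{sec:finite} concerns the torus, and Section \ref{sec:infinite} passes to infinite volume. We prove Theorem \ref{thm:unique} in Section \ref{sec:unique}, Theorem \ref{thm:main} in Section \ref{sec:class}, and Theorem \ref{thm:stable} in Section \ref{sec:stable}. Section \ref{sec:open} lists some open questions. The appendix recalls two standard identities and constructs a reference matching.

\subsection*{Notations}
The letter $x$ denotes a red point and $y$ a blue point. We write $\omega\sm x$ for $\omega$ with $x$ deleted, $\Lambda_R=[0,R)^d$, and $b(z)$ for the blue point nearest to $z$. A \textbf{fractional matching} is a nonnegative array $N(x,y)$ whose rows and columns sum to one. For these we put $\av{g}_N=\E\sum_{x\in\Lambda_1}\sum_yN(x,y)g(x,y)$, where $g$ may be a jointly invariant random array. Conditional expectations of invariant arrays given $\omega$ are taken in versions that commute with translations. Constants $C$ do not depend on $n$ or $R$ and may change from line to line.

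\section{Perturbation of the Optimal Matching on Finite Tori}\label{sec:finite}

Until the end of Section \ref{sec:unique} we fix an admissible $\zeta$ and write $c=c_\zeta$. Both on $\R^d$ and on $\T_n$,
\begin{equation}\label{eq:coercive}
C^{-1}|y-x|^\gamma-C\le c(x,y)\le C(1+|y-x|^\gamma).
\end{equation}
In particular, the torus cost agrees with the Euclidean one on any fixed ball once $n$ is large.

\begin{lem}\label{lem:null}
For $y\ne y'$ and $t\in\R$, the set $\{z:c(z,y)-c(z,y')=t\}$ is Lebesgue null. Consequently, almost surely no two distinct matchings of the same finite subset of $\omega$, or of $\omega_n$, have equal cost.
\end{lem}

\begin{proof}
The function in question is real analytic and nonconstant on the connected set $\R^d\sm\{y,y'\}$. On the torus we apply this to each pair of lifts. For the second claim, pick a red point with different partners in the two matchings and integrate over its position.
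\end{proof}

In this section $M=M^{(n)}$. For $\eta\subset\omega_n$ with equally many points of each colour, let $F(\eta)$ be the least cost of a matching of $\eta$. We have
\begin{equation}\label{eq:cost}
|\E F(\omega_n)|\le Cn,\qquad \E\sum_x|Mx-x|^\gamma\le Cn .
\end{equation}
For $\gamma\ge1$ this follows from \eqref{eq:coercive} and Lemma \ref{lem:ref}, since a fractional matching of a finite set is an average of matchings. For $\gamma<1$ it follows by rescaling the known fact that, when $0<\gamma<d/2$, two independent uniform samples of size $n$ in the unit cube can be matched at expected total cost $O(n^{1-\gamma/d})$ \cite{BB,FG}.

\begin{defn}
A \textbf{potential} is a real function $u$ on the blue points. A pair $(x,y)$ is \textbf{$u$-tight} if $y$ minimizes $c(x,\cdot)+u(\cdot)$.
\end{defn}

All the edges of a matching $M$ are $u$-tight if and only if
\begin{equation}\label{eq:w}
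u(y')-u(y)\le w(y,y'):=c(My',y)-c(My',y')\qquad\text{for all }y,y'.
\end{equation}
The triangle inequality and the mean value theorem give
\begin{equation}\label{eq:wbound}
w(y,y')\le\begin{cases}|y-y'|^\gamma&\text{if }\gamma\le1\text{ and }\zeta=0,\\
C|y-y'|\,\bigl(1+|y-y'|+|My'-y'|\bigr)^{\gamma-1}&\text{if }\gamma\ge1.\end{cases}
\end{equation}
These statements apply equally on $\R^d$.

\subsection{Cavity Potentials}
Define
\[
\psi_x(y):=F(\omega_n\sm\{x,y\}),\qquad u:=\psi_{X_1},\qquad u^{x,y}(y'):=F(\omega_n\sm\{X_1,x,y,y'\}),
\]
the last for $x\ne X_1$ and $y'\ne y$. The matchings which realize the values of $u$ are studied in \cite{CSS}, where their union is shown to be a spanning tree. We compare the cavity potentials with $u$ by setting, for $y=Mx$,
\begin{equation}\label{eq:r}
r(y,y'):=(\psi_x-u)(y')-(\psi_x-u)(y),\qquad \rho(y):=\sup_{y'}r(y,y').
\end{equation}

\begin{lem}\label{lem:finite}
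Almost surely the following hold.
\begin{enumerate}[(a)]
\item Every edge of $M$ is $u$-tight.
\item $0\le r(y,y'')\le r(y,y')+r(y',y'')$ and $r(y,y')\le w(y,y')+u(y)-u(y')$.
\item If $x\ne X_1$, $y=Mx$ and $r(y,y')>0$, then $y'$ minimizes $u^{x,y}-u$ over the blue points other than $y$.
\end{enumerate}
Moreover $\E\sum_y\rho(y)\le Cn$.
\end{lem}

\begin{proof}
Give the arc $(y,y')$ of the complete directed graph on the blue points the length $w(y,y')$. This is the change in cost when the partner of $y'$ is reassigned to $y$. Since $M$ is optimal, cycles have nonnegative length. Hence the shortest path distance $\ell$ is finite and satisfies the triangle inequality.

Let $y=Mx$, and superimpose $M\sm\{(x,y)\}$ with any matching of $\omega_n\sm\{x,y'\}$. The difference consists of a path from $y$ to $y'$ and some cycles, and the difference in cost is their total length. Conversely, switching $M$ along a simple path from $y$ to $y'$ gives a matching of $\omega_n\sm\{x,y'\}$. Therefore $\psi_x(y')-\psi_x(y)=\ell(y,y')$. With $y_*:=MX_1$ we obtain
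\begin{equation}\label{eq:ell}
u(y)-u(y_*)=\ell(y_*,y),\qquad r(y,y')=\ell(y_*,y)+\ell(y,y')-\ell(y_*,y').
\end{equation}
Now (a) and (b) follow from the triangle inequality and $\ell\le w$.

For (c), adding the edge $(x,y)$ to a matching shows that $u\le u^{x,y}+c(x,y)$ at every blue point other than $y$. The matching realizing $u(y')$ comes from switching $M$ along a shortest path from $y_*$ to $y'$. If $r(y,y')>0$, this path avoids $y$ by \eqref{eq:ell}. The matching then contains $(x,y)$, so equality holds at $y'$.

It remains to bound $\rho$. By \eqref{eq:ell}, $\rho(y)\le\ell(y_*,y)+\ell(y,y_*)$. Given the unlabelled points, $y_*$ is a uniformly chosen blue point. Hence
\[
\frac1n\E\sum_y\rho(y)\le\frac2n\E\sum_y\ell(y_*,y)=2\Bigl(\frac1n\E\sum_yu(y)-\E u(y_*)\Bigr).
\]
For $z\in\T_n$ let $Tz$ minimize $c(z,\cdot)+u(\cdot)$. The pair $(u,T)$ is independent of $X_1$, and $TX_1=y_*$. Take a fresh sample of $n$ uniform red points, match it optimally to the blue points, and let $z_y$ be the point matched to $y$. Each fresh point has the same joint law with $(u,T)$ as $X_1$. Thus
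\[
\frac1n\E\sum_yu(Tz_y)=\E u(y_*),\qquad \frac1n\E\sum_y|Tz_y-z_y|^\gamma=\E|MX_1-X_1|^\gamma .
\]
By \eqref{eq:w} and \eqref{eq:coercive},
\[
u(y)-u(Tz_y)\le C\bigl(1+|My-y|^\gamma+|y-z_y|^\gamma+|z_y-Tz_y|^\gamma\bigr).
\]
Averaging over $y$ and applying \eqref{eq:cost} to each term completes the proof.
\end{proof}

\section{Matchings in Infinite Volume and Their Potentials}\label{sec:infinite}

\subsection{Invariant potentials}
In infinite volume, potentials are considered modulo additive constants. A random potential is invariant if its differences are jointly invariant with $\omega$. A \textbf{ray} is a one-sided infinite simple path.

\begin{lem}\label{lem:BK}
Let $u$ be an invariant potential. Almost surely the $u$-tight pairs form a forest in which at most two rays start from any vertex.
\end{lem}

\begin{proof}
A cycle of tight pairs would give two matchings of equal cost, contrary to Lemma \ref{lem:null}. So there are at most as many tight edges inside $\Lambda_R$ as points, and the expected number of tight edges per unit volume is at most $2$. By dominated convergence, the expected number of tight edges with exactly one endpoint in $\Lambda_R$ is $o(R^d)$. We now argue as in \cite{BK}. The vertices of $\Lambda_R$ from which three otherwise disjoint rays start are no more numerous than these edges, because a finite forest has at least as many leaves as vertices of degree three or more. By invariance there are no such vertices. Three distinct rays with a common start would produce one.
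\end{proof}

For a potential $u$ put $U(z):=u(b(z))-u(b(0))$.

\begin{lem}\label{lem:U}
Let $\gamma\ge1$. Suppose $(\omega,M,u)$ is invariant, $M$ has finite cost and its edges are $u$-tight. Then for some $q>1$, $\E|U(z)|^q$ is locally bounded in $z$. The same holds on $\T_n$, uniformly in $n$, for the pair $(M^{(n)},u)$ of Section \ref{sec:finite}.
\end{lem}

\begin{proof}
For $t\ge2$, a union bound over the blue points in a ball gives
\[
\P(|Mb(0)-b(0)|>t)\le\P(|b(0)|>\log t)+C(\log t)^dt^{-\gamma}.
\]
So $|Mb(0)-b(0)|$ has bounded moments of every order less than $\gamma$, while $|b(0)|$ has all moments. Now use \eqref{eq:w}, \eqref{eq:wbound} and H\"older's inequality.
\end{proof}

A \textbf{dual pair} consists of functions $\varphi$ on $\cR$ and $u$ on $\cB$, modulo a common constant, such that $\varphi(x)-u(y)\le c(x,y)$ for all $x,y$. We abbreviate $\av{\varphi(x)-u(y)}_N$ to $\av{\varphi-u}_N$. On a torus this number does not depend on $N$. The next lemma gives the same conclusion on $\R^d$ for potentials of zero slope.

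\begin{lem}\label{lem:dual}
Let $(\varphi,u)$ be an invariant dual pair. Assume one of the following.
\begin{itemize}
\item $\gamma<1$ and $|u(y)-u(y')|\le|y-y'|^\gamma$ for all $y,y'$.
\item $\gamma\ge1$, $(\omega,\varphi,u)$ is ergodic, $\E|U(z)|$ is locally bounded, and $\E U(z)=0$ for all $z$.
\end{itemize}
Then $\av{\varphi-u}_N\in[-\infty,\infty)$ takes the same value for all fractional matchings $N$ of finite cost that are jointly invariant with $(\omega,\varphi,u)$.
\end{lem}

\begin{proof}
Fix two such fractional matchings, and let $\delta_R$ be the larger of their values of $\av{1\wedge(|y-x|/R)}$. Put $\bar u(z)=\int_{\Lambda_1}u(b(z+h))\,dh$. We first find constants $L_R\to\infty$ and random centerings $m_R$ such that, for $z$ uniform in $\Lambda_R$,
\begin{equation}\label{eq:flat}
L_R\delta_R\to0,\qquad (\bar u(z)-m_R)/L_R\to0\text{ in probability}.
\end{equation}
If $\gamma<1$, then $\delta_R=o(R^{-\gamma})$ by dominated convergence and $\E|\bar u(z)-\bar u(0)|\le CR^\gamma$, so we can take $m_R=\bar u(0)$. If $\gamma\ge1$, then $\delta_R\le C/R$, and $\nabla\bar u$ is an ergodic integrable field of mean zero. Let $\bar u_K(z)$ be the average of $\bar u$ over $z+\Lambda_K$, and let $m_R=\bar u_R(0)$. The Poincar\'e inequality gives
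\[
\E|\bar u(z)-m_R|\le CR\,\E|\nabla\bar u_K(0)|+2\,\E|\bar u(0)-\bar u_K(0)|.
\]
By the ergodic theorem $\E|\nabla\bar u_K(0)|\to0$ as $K\to\infty$, so the left side is $o(R)$. In both cases a suitable $L_R$ exists.

Call a point of $\Lambda_R$ bad if the value of $\varphi$ or $u$ there differs from $m_R$ by more than $L_R$. The largest difference between $\bar u(z)$ and the values at the points of $z+\Lambda_1$ is a finite stationary random variable. Hence \eqref{eq:flat} shows that the expected number of bad points is $o(R^d)$.

Let $[t]$ be $t-m_R$ truncated to $[-L_R,L_R]$, and let
\[
S_R=\sum_{x\in\Lambda_R}[\varphi(x)]-\sum_{y\in\Lambda_R}[u(y)] .
\]
For either of our fractional matchings $N$,
\[
S_R=\sum_{x\in\Lambda_R}\sum_yN(x,y)\bigl([\varphi(x)]-[u(y)]\bigr)+\mathrm{Err}.
\]
The error comes from pairs with exactly one endpoint in $\Lambda_R$, so $\E|\mathrm{Err}|\le CR^dL_R\delta_R=o(R^d)$. The difference $[\varphi(x)]-[u(y)]$ lies between $0$ and $\varphi(x)-u(y)$, and it equals the latter except on a set of pairs of expected $N$-mass $o(R^d)$. Treating the positive and negative parts separately, the first of which is integrable, we get $R^{-d}\E S_R\to\av{\varphi-u}_N$. Since $S_R$ does not involve $N$, the lemma follows.
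\end{proof}

\subsection{Defining the limit}\label{sec:limit}
On the torus put $u':=u^{X_2,Y_1}$, and consider
\[
\Xi_n=\bigl(M^{(n)},\,u,\,u',\,(\psi_x)_x,\,(u^{x,y})_{x,y}\bigr).
\]
Label the points of each colour by their distance from the origin, and record each potential through its differences. Then $\Xi_n$ is an array indexed by a fixed countable set, each entry being defined with probability tending to one. Exchangeability gives, for bounded $h$,
\begin{align}
\E\sum_xh(x,\omega_n\sm x,\psi_x)&=\int_{\T_n}\E h(z,\omega_n\sm X_1,u)\,dz,\label{eq:cav1}\\
\E\sum_{x\ne X_1}\sum_yh(x,y,\omega_n\sm\{x,y\},u^{x,y})&=\frac{n-1}n\iint_{\T_n^2}\E h(z,z',\omega_n\sm\{X_2,Y_1\},u')\,dz\,dz'.\label{eq:cav2}
\end{align}
The entries of $M^{(n)}$ and $u$ are tight by \eqref{eq:cost}, \eqref{eq:w} and \eqref{eq:wbound}. So are those of $u'$, which plays the role of $u$ for a system of $n-1$ points of each colour. The remaining entries are then tight by \eqref{eq:cav1} and \eqref{eq:cav2}.

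Thus every sequence of $n$ has a subsequence along which $(\omega,\Xi_n)$ converges in law to a limit
\[
(\omega,\Xi)=\bigl(\omega,M,u,u',(\psi_x),(u^{x,y})\bigr),
\]
and $\E F(\omega_n)/n$ converges to a number $\beta$. For $\gamma\ge1$ we also require the convergence in Lemma \ref{lem:ref}. Since the law of $\omega$ is fixed, we may use bounded test functions that are continuous in $\Xi$ and only measurable in $\omega$. In particular, the limit inherits translation invariance from the tori.

By \eqref{eq:cost} and Fatou's lemma, $M$ is a matching of finite cost with $\av{c}_M\le\beta$. Define $r$ and $\rho$ by \eqref{eq:r}. Properties (a)--(c) of Lemma \ref{lem:finite} are closed conditions, so they hold in the limit, where $X_1$ is no longer present. Property (a) implies that $M$ is $\gamma$-minimal, because the tilt cancels in a finite rearrangement. Fatou's lemma also gives
\begin{equation}\label{eq:rho}
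\E\sum_{y\in\Lambda_1}\rho(y)<\infty .
\end{equation}
Let $Q(\omega)$ and $Q'(\omega)$ be the conditional laws of $u$ and $u'$ given $\omega$.

\begin{lem}\label{lem:cavity}
Almost surely, for all $x$ and $y$, the conditional laws of $\psi_x$ and $u^{x,y}$ given $\omega$ are $Q(\omega\sm x)$ and $Q'(\omega\sm\{x,y\})$. Furthermore, the function $c(x,\cdot)+\psi_x(\cdot)$ is injective.
\end{lem}

\begin{proof}
Take $h$ in \eqref{eq:cav1} with bounded support in its first argument, depending only on a bounded window, and continuous in the potential. Letting $n\to\infty$ gives
\[
\E\sum_xh(x,\omega\sm x,\psi_x)=\int_{\R^d}\E h(z,\omega,u)\,dz .
\]
This extends to all measurable $h\ge0$. By the Mecke formula \eqref{eq:mecke}, the right side equals $\E\sum_x\int h(x,\omega\sm x,\psi)\,Q(\omega\sm x)(d\psi)$, which identifies the conditional law of $\psi_x$. The same argument applies to \eqref{eq:cav2}. Injectivity follows from the displayed identity and Lemma \ref{lem:null}.
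\end{proof}

\begin{lem}\label{lem:slack}
The matching $M$ minimizes $\av{c}$ over invariant matchings, and for $\gamma\ge1$ the minimum is $\beta$. If $M'$ is a minimizer which is conditionally independent of $\Xi$ given $\omega$, then almost surely every edge of $M'$ is $u$-tight.
\end{lem}

\begin{proof}
Put $\varphi(x)=c(x,Mx)+u(Mx)$, so that $(\varphi,u)$ is a dual pair. Let $M'$ be any invariant matching of finite cost, taken conditionally independent of $\Xi$ given $\omega$. We claim that
\begin{equation}\label{eq:claim}
\av{\varphi-u}_{M'}\ge\av{c}_M .
\end{equation}
For $\gamma<1$, this is Lemma \ref{lem:dual} applied to $M$ and $M'$.

Let $\gamma\ge1$, and let $(\Phi,\Psi)$ be the conditional expectation of $(\varphi,u)$ given $\omega$. It is well defined, since \eqref{eq:w} and \eqref{eq:coercive} give
\[
|\varphi(x)-u(y)|\le C\bigl(1+|y-x|^\gamma+|Mx-x|^\gamma+|My-y|^\gamma\bigr).
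\]
It is a dual pair and a function of $\omega$, hence ergodic. On the torus $\E U(z)=0$ by translation invariance, and this passes to the limit by Lemma \ref{lem:U}. So Lemma \ref{lem:dual} applies to $(\Phi,\Psi)$. With $N_n$ and $N$ as in Lemma \ref{lem:ref}, conditional independence gives
\[
\av{\varphi-u}_{M'}=\av{\Phi-\Psi}_{M'}=\av{\Phi-\Psi}_N=\av{\varphi-u}_N .
\]
On the torus, $\av{\varphi-u}_{N_n}=\E F(\omega_n)/n$. Also $\av{c}_{N_n}\to\av{c}_N$ by uniform integrability. Fatou's lemma, applied to $c-\varphi+u\ge0$, now yields $\av{\varphi-u}_N\ge\beta\ge\av{c}_M$. This proves \eqref{eq:claim}.

We conclude that $\av{c}_{M'}\ge\av{c}_M+\av{c-\varphi+u}_{M'}$. The last term is nonnegative, and it vanishes only if the edges of $M'$ are $u$-tight. For $\gamma\ge1$ we also showed $\av{c}_{M'}\ge\beta$, so the minimum is $\beta$.
\end{proof}

\section{Proof of Uniqueness}\label{sec:unique}

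Let $M'$ be any invariant minimizer, sampled independently of $\Xi$ given $\omega$. We superimpose the conditional laws of $M$ and $M'$ by setting
\[
\pi(x,y)=\tfrac12\P(Mx=y\mid\omega)+\tfrac12\P(M'x=y\mid\omega),\qquad Z=\{(x,y):0<\pi(x,y)<1\}.
\]
The graph $Z$ is a function of $\omega$. Our aim is to show that it is empty.

\begin{lem}\label{lem:paths}
Almost surely $Z$ is a disjoint union of bi-infinite paths, all of whose edges are $u$-tight.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:slack} to $M'$ and to a conditionally independent copy of $M$. By conditional independence, every pair with $\pi(x,y)>0$ is almost surely $u$-tight. Since $\pi$ is a fractional matching, every vertex incident to $Z$ has degree at least two in $Z$. As $Z$ is a forest, each of its edges at a vertex begins a ray. By Lemma \ref{lem:BK}, all the degrees are exactly two.
\end{proof}

An edge $(x_0,y_0)$ of $Z$ determines a labelling $(\dots,x_{-1},y_{-1},x_0,y_0,x_1,y_1,\dots)$ of its path. Deleting $x_0$ leaves two rays,
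\[
P^+=(y_0,x_1,y_1,\dots),\qquad P^-=(y_{-1},x_{-1},y_{-2},\dots).
\]
Tightness of the edges means that
\begin{equation}\label{eq:s}
u(y_i)-u(y_{i-1})=s_i:=c(x_i,y_{i-1})-c(x_i,y_i).
\end{equation}
Almost surely $M$ uses only pairs with $\pi>0$. So either $Mx_i=y_i$ for all $i$, and we say that $M$ is \textbf{forward} on the path, or $Mx_i=y_{i-1}$ for all $i$, and we say that it is \textbf{backward}. By Lemma \ref{lem:finite}(b) and \eqref{eq:s},
\begin{equation}\label{eq:zero}
r(y_i,y_k)=0\quad\text{for all }k\ge i\text{ if $M$ is forward, and for all }k\le i\text{ if $M$ is backward}.
\end{equation}

\subsection{Nonexistence of bi-infinite paths}
We show that $x_0$ is confined to a null set determined by $\omega\sm x_0$. There are two steps. First, the other points leave only countably many choices for the rays. Second, the other points and the rays determine $s_0$.

For a configuration $\eta$, let $\mathcal C(\eta)$ be the set of rays which, with positive probability, consist of tight pairs under $Q(\eta)$, or under $Q'(\eta\sm y)$ for some blue point $y$ of $\eta$.

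\begin{lem}\label{lem:countable}
The set $\mathcal C(\omega)$ is almost surely countable. Almost surely, for every edge $(x_0,y_0)$ of $Z$, both $P^+$ and $P^-$ belong to $\mathcal C(\omega\sm x_0)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:BK}, the $Q(\omega)$-probabilities that the various rays from a given vertex are tight add up to at most $2$. So only countably many are positive. The same holds for $Q'(\omega)$, and hence for every $Q'(\omega\sm y)$ by the Mecke formula.

The second claim is unaffected by reversing the path. We may therefore assume that $M$ is forward with positive conditional probability given $\omega$, and we work on that event. By \eqref{eq:r} and \eqref{eq:zero}, each $y_k$ with $k\ge0$ minimizes $\psi_{x_0}-u$. The edges of $P^+$ are $u$-tight, so they are also $\psi_{x_0}$-tight.

Next, \eqref{eq:r} and \eqref{eq:s} give
\[
r(y_0,y_{-1})=\bigl(c(x_0,y_{-1})+\psi_{x_0}(y_{-1})\bigr)-\bigl(c(x_0,y_0)+\psi_{x_0}(y_0)\bigr),
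\]
which is nonzero by Lemma \ref{lem:cavity}. For $k\ge1$ the triangle inequality and \eqref{eq:zero} then give $r(y_0,y_{-k})\ge r(y_0,y_{-1})>0$. By Lemma \ref{lem:finite}(c), each $y_{-k}$ minimizes $u^{x_0,y_0}-u$. So the edges of $P^-$ are $u^{x_0,y_0}$-tight. Both conclusions hold with positive conditional probability given $\omega$, and Lemma \ref{lem:cavity} finishes the proof.
\end{proof}

\begin{lem}\label{lem:rigid}
There is a function $\Theta$ such that almost surely, for every edge $(x_0,y_0)$ of $Z$,
\[
c(x_0,y_{-1})-c(x_0,y_0)=\Theta(\omega\sm x_0,P^+,P^-).
\]
\end{lem}

\begin{proof}
We define the signed price of switching the path, as seen from $x_i$, by
\begin{equation}\label{eq:lambda}
\lambda_i:=\lim_{k\to\infty}\bigl(r(Mx_i,y_k)-r(Mx_i,y_{-k})\bigr)
=\lim_{k\to\infty}\Bigl(\psi_{x_i}(y_k)-\psi_{x_i}(y_{-k})-\sum_{j=1-k}^ks_j\Bigr).
\end{equation}
The two expressions agree by \eqref{eq:r} and \eqref{eq:s}. By \eqref{eq:zero} and the triangle inequality, $k\mapsto r(Mx_i,y_k)$ is monotone on $\Z$. It takes values in $[0,\rho(Mx_i)]$, so it has finite limits at both ends. Thus $\lambda_i$ exists and does not depend on where the labelling is centred.

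If $M$ is forward, then $\lambda_i=-\lim_kr(y_i,y_{-k})$ and $r(y_i,\cdot)\le r(y_{i+1},\cdot)$. If $M$ is backward, then $\lambda_i=\lim_kr(y_{i-1},y_k)$ and $r(y_i,\cdot)\le r(y_{i-1},\cdot)$. In both cases $\lambda_{i+1}\le\lambda_i$. Hence $\bar\lambda_i:=\E(\lambda_i\mid\omega)$ is nonincreasing in $i$.

Let $\mu$ be the finite measure which describes $\omega$ and $y_0$ as seen from $x_0$, obtained by summing over the edges $(x_0,y_0)$ of $Z$ with $x_0\in\Lambda_1$ and taking expectations. The map $(x_0,y_0)\mapsto(x_1,y_1)$ is a bijection of the edges of $Z$ which commutes with translations. By the mass transport principle it preserves $\mu$. By \eqref{eq:rho}, $\bar\lambda_0\in L^1(\mu)$. The sequence $(\bar\lambda_i)$ is stationary and monotone, and therefore constant.

We now compute $\bar\lambda_0$ in two ways. First, choose bounded functions $H_m$, depending only on $y_0-x_0$ and on the points within distance $m$ of $x_0$ as seen from $x_0$, such that $\|H_m-\bar\lambda_0\|_{L^1(\mu)}\le2^{-m}$. By Birkhoff's theorem the limit
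\[
\bar H_m=\lim_{k\to\infty}\frac1k\sum_{i=1}^kH_m(\omega;x_i,y_i)
\]
exists almost everywhere. Since $\bar\lambda_0$ is invariant under the shift, $\|\bar H_m-\bar\lambda_0\|_{L^1(\mu)}\le2^{-m}$, and so $\bar H_m\to\bar\lambda_0$ almost everywhere. Only finitely many $x_i$ lie within distance $m$ of $x_0$. Thus $\bar H_m$ is unchanged when $\omega$ is replaced by $\omega\sm x_0$, and
\begin{equation}\label{eq:first}
\bar\lambda_0=\lim_{m\to\infty}\lim_{k\to\infty}\frac1k\sum_{i=1}^kH_m(\omega\sm x_0;x_i,y_i).
\end{equation}

Second, the terms in \eqref{eq:lambda} for $i=0$ are dominated by $\rho(y_0)+\rho(y_{-1})$, which is conditionally integrable by \eqref{eq:rho}. Dominated convergence and Lemma \ref{lem:cavity} give
\begin{equation}\label{eq:second}
\bar\lambda_0+s_0=\lim_{k\to\infty}\Bigl(\int\bigl(\psi(y_k)-\psi(y_{-k})\bigr)\,Q(\omega\sm x_0)(d\psi)-\sum_{\substack{-k<j\le k\\ j\ne0}}s_j\Bigr).
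\end{equation}
The right sides of \eqref{eq:first} and \eqref{eq:second} depend only on $(\omega\sm x_0,P^+,P^-)$. Let $\Theta$ be the second minus the first, and zero where this is undefined.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
For a configuration $\eta$, let $\mathcal N(\eta)$ be the union of the sets
\[
\{z:c(z,y')-c(z,y)=\Theta(\eta,P,P')\}
\]
over all $P,P'\in\mathcal C(\eta)$ which start at distinct blue points $y,y'$. By Lemmas \ref{lem:null} and \ref{lem:countable}, $\mathcal N(\omega)$ is almost surely Lebesgue null. By Lemmas \ref{lem:countable} and \ref{lem:rigid}, almost surely every red vertex $x$ of $Z$ lies in $\mathcal N(\omega\sm x)$.

Let $A(\omega)$ be the set of $z$ such that a red point added at $z$ is a vertex of $Z(\omega\cup z)$. By the Mecke formula, $A(\omega)$ is almost surely contained in $\mathcal N(\omega)$ up to a null set, so it is null. By the same formula, the expected number of red vertices of $Z$ is the expected volume of $A(\omega)$. Hence $Z$ is almost surely empty.

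It follows that $\pi$ takes only the values $0$ and $1$. So $M=M'$ almost surely, and this matching is a function $M^\zeta$ of $\omega$. Since $M'$ was arbitrary, the minimizer is unique. By Lemma \ref{lem:slack}, every subsequential limit of $(\omega,M^{(n)})$ is $(\omega,M^\zeta)$. Testing against the indicator that a matching agrees with $M^\zeta(\omega)$ on a fixed ball gives the last assertion.
\end{proof}

\section{Classification of Minimal Matchings}\label{sec:class}

In this section $M$ is an arbitrary ergodic $\gamma$-minimal matching, and tightness refers to the untilted cost $c=c_0$. We use the factor $M^0$ of Theorem \ref{thm:unique} for comparison. By uniqueness, the law of $(\omega,M^0)$ is invariant under all isometries.

\begin{lem}\label{lem:potential}
There is a potential $u$, which is a function of $(\omega,M)$ commuting with translations, such that every edge of $M$ is $u$-tight.
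\end{lem}

\begin{proof}
We average over the base point, as is done for Busemann functions in \cite{DH}. By $\gamma$-minimality, cycles have nonnegative length for the arc lengths $w$ of \eqref{eq:w}. So the infimum of the lengths of paths from $b(z)$ to $y$ is finite, and as a function of $y$ it satisfies \eqref{eq:w}. Take $z$ uniform in $[-R,R]^d$. The differences of this potential are bounded by functions of $(\omega,M)$, so it has a subsequential limit in law, jointly with $(\omega,M)$, as $R\to\infty$. The limit is invariant and satisfies \eqref{eq:w}. Let $u$ be its conditional expectation given $(\omega,M)$.
\end{proof}

We fix this $u$ and put $\varphi(x)=c(x,Mx)+u(Mx)$.

\subsection{Moment Bounds}

\begin{lem}\label{lem:moment1}
If $\gamma\le1$, then $M$ has finite cost. If $\gamma=1$, then moreover $\E U(z)=s\cdot z$ for some $s$ with $|s|<1$.
\end{lem}

\begin{proof}
Here $c$ is a metric, and $u$ is $1$-Lipschitz for it by \eqref{eq:wbound}. The formula $\varphi(z)=\inf_y(c(z,y)+u(y))$ extends both $\varphi$ and $u$ to a function on $\R^d$ with the same property. Let $\varphi_R(z)$ be its average over $z+\Lambda_R$, which is again $1$-Lipschitz for $c$. Then $g=\varphi-\varphi_R$ is a bounded stationary field. By mass transport,
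\begin{equation}\label{eq:g}
\av{g(x)-g(y)}_M=\av{g(x)-g(y)}_{M^0}\le2\av{c}_{M^0}.
\end{equation}
On an edge $(x,y)$ of $M$,
\[
g(x)-g(y)=c(x,y)+\varphi_R(y)-\varphi_R(x)\ge0 .
\]
If $\gamma<1$, then $|\nabla\varphi_R|\le CR^{\gamma-1}$, and Fatou's lemma in \eqref{eq:g} gives $\av{c}_M<\infty$.

If $\gamma=1$, the ergodic theorem gives $\nabla\varphi_R\to s:=\E\nabla\varphi$ almost surely. Hence $\av{|y-x|+s\cdot(y-x)}_M<\infty$, and it suffices to show $|s|<1$. If $|s|=1$, then $\nabla\varphi=s$ almost everywhere, since $|\nabla\varphi|\le1$. Every edge of $M$ is then parallel to $s$, which has probability zero. Finally, $\varphi(z)-u(b(z))$ is stationary and integrable, so $\E U(z)=s\cdot z$.
\end{proof}

\begin{lem}\label{lem:moment2}
If $\gamma>1$, then $M$ has finite cost.
\end{lem}

\begin{proof}
The first step follows \cite{HMO1,HMO2}. The others adapt the usual derivation of a reverse H\"older inequality in elliptic regularity. All estimates hold almost surely for all large $R$, with deterministic constants.

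\emph{Step 1: edges grow sublinearly.} Choose $K$ so that edges of length at most $K$ have positive density. By the ergodic theorem, for each $\delta>0$ and all large $R$, every ball of radius $\delta R$ centred in $[-R,R]^d$ contains such an edge. Fix $\eps>0$, and suppose that an edge $(x,y)$ has length $L\ge\eps\max(|x|,|y|)$. If $L$ is large, there is another edge within distance $\delta L$ of its midpoint. Exchanging partners produces two edges of total cost at most $2(\frac12+\delta)^\gamma L^\gamma$. This is less than $L^\gamma$ for small $\delta$, contradicting minimality. So there are only finitely many such edges $(x,y)$. The same applies to $M^0$.

\emph{Step 2: a Sobolev inequality.} Put $D(x)=1+|Mx-x|$ and $\gamma'=\gamma/(\gamma-1)$. For $f$ defined on $\cR$ or on $\Z^d$, let $\|f\|_{t,R}^t$ be $R^{-d}$ times the sum of $|f|^t$ over $[-R,R]^d$. We claim that for some $a\in[1,\gamma)$ and suitable centerings $m_R$,
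\begin{equation}\label{eq:sobolev}
\|\varphi-m_R\|_{\gamma',4R}\le CR\,\|D\|_{a,8R}^{\gamma-1}.
\end{equation}
Choose $1<q<q_1<\gamma'<t$ with $1/q-1/t<1/d$ and $a:=(\gamma-1)q_1\ge1$. For $k\in\Z^d$, let $\xi_k$ be the nearest red point and $f(k)=\varphi(\xi_k)$. Let $B_k$ be the ball around $k$ of radius $l_k=|\xi_k-k|+2d$. It contains $k+\Lambda_1$, and it contains $\xi_{k'}$ for every neighbour $k'$ of $k$. Let $G(k)$ be the oscillation of $\varphi$ over $\cR\cap B_k$. Since $\varphi(x')-\varphi(x)\le c(x',Mx)-c(x,Mx)$,
\[
G(k)\le Cl_k^\gamma\max_{x\in B_k}D(x)^{\gamma-1}.
\]
The weights $\sum_{k:x\in B_k}l_k^{\gamma q}$ and the counts $|\cR\cap(k+\Lambda_1)|$ have all moments, and $l_k=o(|k|)$ almost surely. H\"older's inequality and the ergodic theorem therefore give
\[
\|G\|_{q,5R}\le C\|D\|_{a,8R}^{\gamma-1},\qquad
\|\varphi-m_R\|_{\gamma',4R}\le C\bigl(\|f-m_R\|_{t,5R}+\|G\|_{t,5R}\bigr).
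\]
Let $m_R$ be the mean of $f$ over $[-5R,5R]^d$. Since $G$ bounds the discrete gradient of $f$, the Sobolev--Poincar\'e inequality on lattice boxes gives $\|f-m_R\|_{t,5R}\le CR\|G\|_{q,5R}$. Also $\|G\|_{t,5R}\le CR^{d/q-d/t}\|G\|_{q,5R}\le CR\|G\|_{q,5R}$. This proves \eqref{eq:sobolev}.

\emph{Step 3: comparison with $M^0$.} Let $\chi:\R^d\to[0,1]$ be $R^{-1}$-Lipschitz, equal to $1$ on $[-2R,2R]^d$, and supported in $[-3R,3R]^d$. For any matching $P$, the quantity
\[
\sum_x\chi(Px)\bigl(\varphi(x)-u(Px)\bigr)+\sum_x\bigl(\chi(x)-\chi(Px)\bigr)\bigl(\varphi(x)-m_R\bigr)
\]
equals $\sum_x\chi(x)(\varphi(x)-m_R)-\sum_y\chi(y)(u(y)-m_R)$, so it does not depend on $P$. Compare $P=M$ with $P=M^0$. By Step 1, only $x\in[-4R,4R]^d$ contribute. For $M$ the first sum is at least the total cost of the red points in $[-R,R]^d$, and for $M^0$ it is at most $CR^d$. We bound the second sums by H\"older's inequality and \eqref{eq:sobolev}. With $e(R)=\|D\|_{\gamma,R}$, the result is
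\[
e(R)^\gamma\le C+Ce(8R)\,\|D\|_{a,8R}^{\gamma-1}.
\]

\emph{Step 4: iteration.} Given $\eps>0$, choose $K$ so that the red points with $D>K$ have density less than $\eps$. H\"older's inequality gives $\|D\|_{a,8R}\le CK+C\eps^{1/a-1/\gamma}e(8R)$, with $C$ independent of $\eps$ and $K$. Taking $\eps$ small and using Young's inequality, we obtain
\[
e(R)^\gamma\le C'+\tfrac12\,8^{-\gamma}e(8R)^\gamma .
\]
By Step 1, $e(R)\le CR$. Iterating gives $e(R)^\gamma\le2C'$ for all large $R$, and the ergodic theorem completes the proof.
\end{proof}

\subsection{Proof of the Classification}

\begin{lem}\label{lem:identify}
There is an admissible $\zeta$ such that $M=M^\zeta$ almost surely.
\end{lem}

\begin{proof}
We now know that $M$ has finite cost. If $\gamma<1$, let $\zeta=0$. If $\gamma\ge1$, the function $\E U(z)$ is additive, and it is locally bounded by Lemma \ref{lem:U}. So it equals $-\zeta\cdot z$ for some $\zeta$, which is admissible by Lemma \ref{lem:moment1}. The functions $\tilde\varphi(x)=\varphi(x)+\zeta\cdot x$ and $\tilde u(y)=u(y)+\zeta\cdot y$ form a dual pair for $c_\zeta$ which satisfies the hypotheses of Lemma \ref{lem:dual}. Hence
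\[
\av{c_\zeta}_M=\av{\tilde\varphi-\tilde u}_M=\av{\tilde\varphi-\tilde u}_{M^\zeta}\le\av{c_\zeta}_{M^\zeta},
\]
and Theorem \ref{thm:unique} applies.
\end{proof}

For $\gamma\ge1$, let $v(\zeta)$ be the mean displacement of $M^\zeta$ and let $\beta(\zeta)=\av{c_\zeta}_{M^\zeta}$. Isometry invariance gives $v(0)=0$.

\begin{lem}\label{lem:onto}
Let $\gamma\ge1$. Every $v\in\R^d$ equals $v(\zeta)$ for some admissible $\zeta$. If $v(\zeta)=v(\zeta')$, then $M^\zeta=M^{\zeta'}$.
\end{lem}

\begin{proof}
If $v(\zeta)=v(\zeta')$, then the optimality of the two matchings shows that they have the same untilted cost. So both minimize $\av{c_\zeta}$, and they are equal.

The function $\beta$ is finite and is an infimum of affine functions, so it is concave and continuous. We next show that $v(\cdot)$ is continuous. Let $\zeta_k\to\zeta$, with $\zeta$ admissible. The costs of the $M^{\zeta_k}$ are bounded, and $\av{c_\zeta}_{M^{\zeta_k}}\to\beta(\zeta)$. By Fatou's lemma and Theorem \ref{thm:unique}, $M^{\zeta_k}\to M^\zeta$ in law. As the means of $c_\zeta$ also converge, $c_\zeta$ is uniformly integrable along the sequence. By \eqref{eq:coercive} so is $|y-x|$, and hence $v(\zeta_k)\to v(\zeta)$.

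Fix $v$, and suppose that $\Gamma(\zeta):=\beta(\zeta)+\zeta\cdot v$ attains its maximum at an admissible $\zeta$. For a unit vector $\theta$ and small $\eps>0$,
\[
\beta(\zeta)\le\beta(\zeta+\eps\theta)+\eps\theta\cdot v(\zeta+\eps\theta)\le\beta(\zeta)+\eps\theta\cdot\bigl(v(\zeta+\eps\theta)-v\bigr).
\]
Letting $\eps\to0$ and varying $\theta$ gives $v(\zeta)=v$. It remains to show that the maximum is attained.

Let $h$ be the displacement of a typical edge of $M^0$. Applying $M^0$ to $(\cR+t,\cB)$ shows that
\[
\beta(\zeta)\le\E|h+t|^\gamma-\zeta\cdot t\qquad\text{for all }t\in\R^d.
\]
If $\gamma>1$, the choice $t=v+\zeta/|\zeta|$ gives $\Gamma(\zeta)\le C-|\zeta|$, which suffices.

Let $\gamma=1$ and choose $t=K\zeta/|\zeta|$. Since $h$ is isotropic and integrable, $\E|h+t|-K\to0$ as $K\to\infty$, uniformly in the direction. Hence $\limsup_{|\zeta|\to1}\Gamma(\zeta)\le|v|$. Now take a unit vector $\theta$ with $\theta\cdot v=|v|$. Each red point pays at least the cost of its cheapest blue point, so
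\[
\frac{\beta((1-\eps)\theta)}{\eps}\ge\E\min_{y\in\cB}\Bigl(|y|+\frac{1-\eps}{\eps}\bigl(|y|-\theta\cdot y\bigr)\Bigr).
\]
The right side tends to infinity as $\eps\to0$, because almost surely no blue point lies on the line through $\theta$. Thus $\Gamma((1-\eps)\theta)>|v|$ for small $\eps$, and the maximum is attained inside the unit ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\gamma<1$ put $M_0=M^0$. For $\gamma\ge1$ put $M_v=M^\zeta$, where $v(\zeta)=v$; this is well defined by Lemma \ref{lem:onto}. By Lemma \ref{lem:identify}, every ergodic $\gamma$-minimal matching is one of these. Given an invariant $\gamma$-minimal matching, decompose its joint law with $\omega$ into ergodic components. Since the Poisson law is ergodic, almost every component has the Poisson law as its first marginal, and so is an ergodic $\gamma$-minimal matching. This proves both parts.
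\end{proof}

\section{Perturbation of Optimal Matchings}\label{sec:stable}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
(i) Replacing $\widehat M^{(n)}$ by $M^{(n)}$ on an event of vanishing probability, we may assume that its excess cost is at most $\delta_nn$, with $\delta_n\to0$. After a uniform random translation of the points and both matchings, their joint law is translation invariant. The edge lengths of $\widehat M^{(n)}$ are tight by \eqref{eq:cost}. So we may include $\widehat M^{(n)}$ in the limit of Section \ref{sec:limit}, obtaining an invariant matching $\widehat M$.

If $\gamma\ge1$, then $\av{c}_{\widehat M}\le\beta$ by Fatou's lemma, so $\widehat M=M^0$ by Lemma \ref{lem:slack} and Theorem \ref{thm:unique}. If $\gamma<1$, note that the excess cost is the sum of the nonnegative terms $c(x,y)-\varphi(x)+u(y)$ over the edges of $\widehat M^{(n)}$. By Fatou's lemma the edges of $\widehat M$ are $u$-tight. So $\widehat M$ is $\gamma$-minimal, and $\widehat M=M^0$ by Theorem \ref{thm:main}. In both cases, the expected number of red points in $\Lambda_1$ with different partners in $M^{(n)}$ and $\widehat M^{(n)}$ tends to zero. This number is $\E|M^{(n)}\Delta\widehat M^{(n)}|/2n$.

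(ii) Fix $\delta>0$. As $M^0$ is a factor, there are a radius $K\ge1$ and a rule which inspects only the points within distance $K$ of a typical red point and finds its partner with probability at least $1-\delta$. By Theorem \ref{thm:unique}, for large $n$ this rule errs on at most $2\delta n$ red points of $\omega_n$ in expectation. The same holds after resampling, since the law is unchanged. The expected number of red points within distance $K$ of the old or new position of a resampled point is at most $CK^d\eps n$. Hence
\[
\limsup_nn^{-1}\E|M^{(n)}\Delta M^{(n,\eps)}|\le8\delta+CK^d\eps .
\]
Let $\eps\to0$ and then $\delta\to0$.
\end{proof}

\section{Open Questions}\label{sec:open}

Our proof gives no rate, and it does not show that a partner can be certified from a finite window. In $d=1$ and for $\gamma<1$, this is known \cite{HJW}.

\begin{question}
How fast does the error of the best rule of range $K$ for $M_0$ decay? For which $d$ and $\gamma$ is $M_0$ a finitary factor?
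\end{question}

Lemma \ref{lem:onto} allows two tilts to produce the same matching. For $\gamma=2$ this does not happen, since $v(\zeta)=\zeta/2$.

\begin{question}
Is $\zeta\mapsto v(\zeta)$ injective for every $\gamma\ge1$?
\end{question}

Finally, our argument does not see matchings that differ from $M_0$ on a set of density zero.

\begin{question}
For $\gamma<1$, in which dimensions $d\ge2$ is $M_0$ almost surely the only $\gamma$-minimal matching, invariant or not?
\end{question}

\section{Appendix}

\subsection{Mass Transport and the Mecke Formula}
Both facts can be found in \cite{LP}. The mass transport principle states that if $g(z,z')\ge0$ is an invariant random array indexed by pairs of points of $\omega$, then
\[
\E\sum_{z\in\Lambda_1}\sum_{z'}g(z,z')=\E\sum_{z'\in\Lambda_1}\sum_zg(z,z').
\]
The Mecke formula states that for measurable $h\ge0$,
\begin{equation}\label{eq:mecke}
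\E\sum_{x\in\cR}h(x,\omega\sm x)=\int_{\R^d}\E h(z,\omega)\,dz,
\end{equation}
and likewise for blue points.

\subsection{A Reference Fractional Matching}
The construction below is the transport scheme of \cite{AKT}. We include it because we need its limit to be a function of the points.

\begin{lem}\label{lem:ref}
Let $d\ge3$. There are fractional matchings $N_n$ of $\omega_n$, which are functions of $\omega_n$ commuting with translations, such that $\sup_n\av{|y-x|^q}_{N_n}<\infty$ for every $q\ge1$. Every sequence of $n$ has a subsequence along which the entries of $N_n$ converge in probability to those of an invariant fractional matching $N$ that is a function of $\omega$.
\end{lem}

\begin{proof}
Write $n^{1/d}=2^ka_n$ with $a_n\in[1,2)$. Take a uniformly shifted fundamental cube of $\T_n$, and bisect it $kd$ times, cycling through the coordinate directions. Each red point $x$ lies in nested boxes $B_0(x)\subset\dots\subset B_{kd}(x)$, where $B_j(x)$ has volume $2^ja_n^d$.

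Consider a box $B$ whose halves contain $m'$ and $m''$ red points, not both zero. Let $T_B$ be the map which is affine on each half and slides the dividing wall so that the two parts have volumes in the ratio $m':m''$. Let $\nu_x$ be the image of the uniform probability measure on $B_0(x)$ under $T_{B_{kd}(x)}\circ\dots\circ T_{B_1(x)}$. By induction, after $j$ steps the mass of the red points in each box of level $j$ is spread uniformly over that box. So the densities satisfy $\sum_x\nu_x=1$. Moreover, $\nu_x$ is uniform on a box whose volume is the number of red points in $B_0(x)$. Define $\nu_y$ for blue points in the same way, and let $N_n(x,y)$ be the average of $\int\nu_x\nu_y\,dz$ over the shift. This is a fractional matching.

The map $T_B$ moves points by at most $\operatorname{diam}(B)\,|m'/(m'+m'')-\frac12|$. Given $x$ and the shift, the number of other red points in $B_j(x)$ is binomial with mean of order $2^j$, and they choose their halves by fair coin tosses. Hence the $j$th displacement has $L^q$ norm at most $C_q2^{j/d-j/2}$. This is summable since $d\ge3$, and the moment bound follows.

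Pass to a subsequence along which $a_n$ converges. Couple the shifts, independently of the points, so that the boxes of each fixed level converge near the origin. For fixed $j$, the image of $B_0(x)$ under the first $j$ maps then converges in probability. The remaining maps move it by an amount which tends to zero in probability as $j\to\infty$, uniformly in $n$. So $\int\nu_x\nu_y\,dz$ converges in probability to a function of $\omega$ and the limiting boxes. It is bounded by $1$, so its average over the shift converges in probability to a function $N(x,y)$ of $\omega$. The limit is invariant, and the moment bound shows that its rows and columns still sum to one.
\end{proof}

\end{document}
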